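\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\newtheorem*{IntroA}{Theorem \ref{main}}
\newtheorem*{IntroB}{Corollary \ref{compact}}
\newtheorem*{IntroC}{Theorem \ref{cyclic}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Gg}{\mathcal G}
\newcommand{\zz}{\mathfrak z}
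\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}

\title{Holonomy asymptotics along every ray in the Hitchin component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that along every ray in Hitchin's parameterization of the $SL(n,\R)$-Hitchin component, every eigenvalue of the holonomy of every closed curve has an exponential growth rate. The rates depend continuously on the ray and are rational combinations of real periods of the spectral curve, which may be singular or non-reduced. It follows that Hitchin's parameterization extends continuously from the radial compactification of the Hitchin base onto Parreau's compactification. For the $n$-cyclic and $(n-1)$-cyclic rays studied by Collier and Li we compute the rates, in every rank, for all closed curves and for parallel transport between any two points.
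\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus at least two, with fundamental group $\Gamma$. Fix a Riemann surface structure $\Sigma$ on $S$ and a square root of its canonical bundle $K$. Hitchin \cite{Hit92} used the nonabelian Hodge correspondence \cite{Hit87,Sim92} to identify a component $Hit_n(S)$ of the $SL(n,\R)$ representation variety with the vector space
\[\Bb=\bigoplus_{j=2}^nH^0(\Sigma,K^j).\]
The Higgs bundle attached to $q=(q_2,\dots,q_n)$ is
\[E=K^{\frac{n-1}2}\oplus\dots\oplus K^{-\frac{n-1}2},\qquad \phi(q)=\tilde e_1+q_2e_1+\dots+q_ne_{n-1}.\]
Here $\tilde e_1$ has ones on the subdiagonal, and $e_j$ is the highest weight vector of the principal $\mathfrak{sl}(2)$ supported on the $j$th superdiagonal. We normalize the nonzero entries of $e_{n-1}$ and $e_{n-2}$ to be $1$. The harmonic metric $h$, with Chern connection $\nabla$, gives a flat connection $D=\nabla+\phi+\phi^*$ and a representation $\rho_q$.

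The \emph{spectral curve} $L_q\subset K$ is the zero set of $\det(\lambda-\phi(q))$, where $\lambda$ is the tautological $1$-form. The \emph{ray} through $q$ is $t\cdot q=(t^2q_2,\dots,t^nq_n)$, $t>0$. Its Higgs bundles are isomorphic to $(E,t\phi(q))$. Denote by $T_{P,P'}(t)$ the corresponding parallel transport between points of the universal cover $\widetilde\Sigma$. The following is the Hitchin WKB problem of Katzarkov, Noll, Pandit and Simpson \cite{KNPS}, for the Hitchin component.

\begin{Question}
How do $\rho_{t\cdot q}$ and $T_{P,P'}(t)$ grow as $t\to\infty$?
\end{Question}

Gaiotto, Moore and Neitzke \cite{GMN} predict that the growth of traces is governed by periods of $\lambda$ on $L_q$. For $n=2$, Wolf \cite{Wolf} showed that the growth rates are intersection numbers with a measured foliation of $q_2$, and recovered Thurston's compactification in this way.

For general $n$ the known results concern paths that avoid the points where sheets of $L_q$ meet. Extending work of Loftin \cite{Lof}, Collier and Li \cite{CL} treated the case in which only $q_n$ or only $q_{n-1}$ is nonzero. They computed $T_{P,P'}(t)$ along straight segments that are short compared with their distance to the zeros. Mochizuki \cite{Moc} found the growth rates along all non-critical paths for generically regular semisimple Higgs fields. Sagman and Smillie \cite{SS} removed the hypothesis on the Higgs field.

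A closed curve need not be homotopic to a non-critical one. Formulas valid for all closed curves were obtained for $n=3$ and $q=(0,q_3)$ by Loftin, Tamburelli and Wolf \cite{LTW} and by Reid \cite{Reid}, and recently for $n=4$ and $q=(0,0,q_4)$ by Ma \cite{Ma}, who lists the cyclic case in higher rank as open. For a general ray with $n\ge3$, the existence of the growth rates does not seem to have been known.

We now state the results. Let $\ell(\rho,\gamma)=(\ell_1\ge\dots\ge\ell_n)$ be the logarithms of the moduli of the eigenvalues of the holonomy of $\rho$ around $\gamma$, and put
\[\Pp(q)=\Big\{2\re\int_\beta\lambda\ :\ \beta\in H_1(L_q;\Q)\Big\}\subset\R .\]

\begin{IntroA}[Holonomy Asymptotics]
For every $n\geq2$, every $q\in\Bb$ and every $\gamma\in\Gamma$, the limit
\[\ell^\infty(q,\gamma)=\lim_{t\to\infty}\frac1t\,\ell(\rho_{t\cdot q},\gamma)\]
exists, and its entries lie in $\Pp(q)$. The convergence is locally uniform in $q$.
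\end{IntroA}

\begin{IntroB}
The map $q\mapsto\rho_q$ extends to a continuous surjection from the radial compactification of $\Bb$ onto the Weyl chamber length compactification of $Hit_n(S)$.
\end{IntroB}

For the two families of \cite{CL} we identify the limit. Suppose that the only nonzero entry of $q$ is $q_b$, with $b=n$ or $b=n-1$. In a coordinate with $q_b=dw^b$ the eigenvalues of $\phi(q)$ are $c_j\,dw$, where the $c_j$ are the roots of $c^n-1$ if $b=n$, and of $c^n-2c$ if $b=n-1$. To a straight segment with displacement $Le^{i\theta}$ assign the vector $\mu\in\R^n$ that lists the numbers $-2L\re(c_je^{i\theta})$ in decreasing order. Extend $\mu$ additively to piecewise straight paths.

\begin{IntroC}[Parallel Transport Asymptotics]
Let $b=n$ or $n-1$. For any $P,P'\in\widetilde\Sigma$, let $[P,P']$ be the geodesic of the flat metric $|q_b|^{2/b}$ joining them. For $\gamma\ne1$, let $c_\gamma$ be a closed geodesic of this metric in the class of $\gamma$. Then
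\[\lim_{t\to\infty}\frac1t\log\big(\text{singular values of }T_{P,P'}(t)\big)=\mu([P,P']),\qquad \ell^\infty(q,\gamma)=\mu(c_\gamma).\]
\end{IntroC}

The geodesics may pass through zeros of any order, in any direction. The parameter called $t$ in \cite{CL} is $t^b$ here.

\begin{Remark}
Our results concern exponential rates. On their short segments, Collier and Li obtain a finer expansion. For general $q$ we do not identify the cycles $\beta$ or treat open paths, and we do not know whether the map of Corollary \ref{compact} is injective on the boundary.
\end{Remark}

We now describe the main ideas. The subsequential limits of $t^{-1}\ell_i$ form an interval, so it suffices to show that they lie in the countable set $\Pp(q)$. We regard a sequence of representations as one representation over a valued field, as in \cite{Par}. In Section \ref{sec:frames} we describe the harmonic metric, up to factors $e^{o(t)}$, by finitely many flat frames over this field. The description is valid even at the points where sheets meet.

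Suppose that a trace $\chi$ grew at a rate outside $\Pp(q)$. In Section \ref{sec:hol} we construct a derivation of the field that changes $\log\chi$ at unit speed and leaves the periods unchanged. Applied to the representation, it gives a tangent vector whose $L^2$ norm is exponentially small. This contradicts a subexponential bound on $d\log\chi$, which is proved in Section \ref{sec:grad}. The bound is nearly immediate on a Riemann surface in which $\gamma$ is the core of a very long cylinder. A second use of derivations shows that, on the Hitchin component, changing the Riemann surface changes the $L^2$ norm only by a factor $e^{o(t)}$.

In Section \ref{sec:cyclic}, positivity of cross ratios takes the place of the Stokes matrix computations of \cite{LTW,Ma}.

\section{Higgs bundle background and polynomial bounds}\label{sec:back}

\subsection{Harmonic bundles}
Fix a conformal metric on $\Sigma$. We write $|\cdot|$ for pointwise norms with respect to $h$, and $\|\cdot\|$, $(\cdot,\cdot)$ for $L^2$ norms and products. The letters $C,c$ denote positive constants that may change from line to line. Put $\psi=\phi+\phi^*$. On sections of $\End E$ we have $D=\nabla+\operatorname{ad}\psi$ and, by \cite{Sim92},
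\[\square:=D^*D=\nabla^*\nabla+(\operatorname{ad}\psi)^*\operatorname{ad}\psi=2(D'')^*D'',\qquad D''=\bar\partial+\operatorname{ad}\phi .\]
In particular $\square s=0$ if $s$ is holomorphic and commutes with $\phi$. For any $s$,
\begin{equation}\label{bochner}
\tfrac12\Delta|s|^2=|\nabla s|^2+|[\psi,s]|^2-\re\langle\square s,s\rangle ,
\end{equation}
and for global sections
\begin{equation}\label{kahler}
\|[\psi,s]\|^2=\re(Ds,[\psi,s]),\qquad \|Ds\|^2=2\|\bar\partial s\|^2+2\|[\phi,s]\|^2 .
\end{equation}

On $\widetilde\Sigma$ we use a flat trivialization, so that $D=d$, and we write $\gamma\cdot Y=\rho(\gamma)Y\rho(\gamma)^{-1}$. A closed $1$-form \emph{represents} a cocycle $\zz:\Gamma\to\mathfrak{sl}(n,\C)$ if it equals $dA$ for a function with $A(\gamma P)=\gamma\cdot A(P)+\zz(\gamma)$. Let $\|\zz\|_\Sigma$ be the least $L^2$ norm of a representative. It is attained by the harmonic one. Complex conjugation preserves this norm, and the real classes form the tangent space of $Hit_n(S)$.

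\subsection{Sequences}
Fix a nonprincipal ultrafilter $\Uu$ on $\N$. Limits of sequences are taken along $\Uu$, and assertions about sequences are meant for $\Uu$-almost all indices.

\begin{Definition}
An \emph{admissible sequence} consists of complex structures $\Sigma_m$ on $S$ converging smoothly to some $\Sigma$, points $q^{(m)}$ of their Hitchin bases converging to some $q$, and numbers $t_m\to\infty$. We choose homomorphisms $\rho_m:\Gamma\to SL(n,\R)$ corresponding to $t_m\cdot q^{(m)}$.

A sequence of numbers $a_m$ is \emph{tame} if $|a_m|\le e^{o(t_m)}$. It is \emph{negligible} if $|a_m|\le e^{-ct_m}$ for some $c>0$. For sections and forms these words refer to the supremum of the $h$-norm, unless $L^2$ is specified. We write $a\approx b$ if $a-b$ is negligible.
\end{Definition}

From now on an admissible sequence is given, and the index $m$ is suppressed. Simpson's estimate \cite{Sim90,Sim92} bounds the norm of a Higgs field linearly in terms of its eigenvalues, so
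\begin{equation}\label{simpson}
|\psi|\le Ct .
\end{equation}
Thus the norm of a flat section changes by a factor at most $e^{Ctd}$ over a distance $d$. After rescaling, the harmonic bundle has bounded geometry on discs of radius $1/t$. Elliptic estimates on these discs show that tame solutions of $\square s=0$ have tame derivatives in the interior, and that a harmonic $1$-form $\alpha$ is bounded by $Ct$ times its local $L^2$ norm. From $|d|s||\le|Ds|+Ct|s|$ we also get
\begin{equation}\label{sup}
\sup|s|\le C\big(t\|s\|+t^{-1}\sup|Ds|\big).
\end{equation}

\subsection{Polynomial bounds}
The next lemma is where the form of the Hitchin section is used. The first step of its proof is the domination argument of Li \cite{Li} and Li--Mochizuki \cite{LM}.

\begin{Lemma}\label{poly}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item Every traceless section $s$ of $\End E$ satisfies $\|s\|\le t^C\|Ds\|$.
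\item The harmonic representative $\alpha$ of any real class satisfies
\[\|\alpha\|\le t^C\sum_{j=1}^{n-1}\big\|\tr\big(\phi^j(\alpha+\alpha^*)^{1,0}\big)\big\| .\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $p=t\cdot q^{(m)}$ and $\phi=\phi(p)$. Let $h_0$ be the harmonic metric of $\phi(0)$, let $F_k$ be the sum of the first $k$ summands of $E$, and put $w_k=\log(\det h|_{F_k}/\det h_0|_{F_k})$. Then $w_0=w_n=0$. By the Hitchin and Gauss equations, the curvature of $\det F_k$ is at most the squared norm of the map $F_k\to (E/F_k)\otimes K$ induced by $\phi$, with equality for $(\phi(0),h_0)$. That map is the identity $F_k/F_{k-1}\to (F_{k+1}/F_k)\otimes K$. Hence
\[\Delta w_k\ge a_k\big(1-e^{w_{k-1}+w_{k+1}-2w_k}\big)\]
for positive functions $a_k$. By the maximum principle, $\max w_k$ is a convex function of $k$, so $w_k\le0$.

A local generator $s_1$ of $F_1$ therefore has bounded $h$-norm, and $|\phi^js_1|\le Ct^j$ by \eqref{simpson}. The standard local frame of $E$ is obtained from $s_1,\phi s_1,\dots,\phi^{n-1}s_1$ by a unipotent matrix that is polynomial in $p$. Thus $h\le t^Ch_0$. Since the determinants agree, $t^{-C}h_0\le h\le t^Ch_0$.

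(1) The isomorphism $(E,\phi(p))\cong(E,t\phi(q^{(m)}))$ is a diagonal matrix of powers of $t$. By \eqref{kahler}, it therefore suffices to have
\[\|s\|_{h_0}\le C\big(\|\bar\partial s\|_{h_0}+\|[\phi(q^{(m)}),s]\|_{h_0}\big).\]
This follows from ellipticity and compactness, because the limit $(E,\phi(q))$ is stable and has only scalar endomorphisms.

(2) The deformation $D+\epsilon\alpha$ corresponds to a tangent vector $\dot p$ of the Hitchin base. Since $\alpha$ is harmonic, $h$ remains harmonic to first order, and the variation of $\bar\partial+\phi$ is
\[\alpha''=\tfrac12(\alpha-\alpha^*)^{0,1}+\tfrac12(\alpha+\alpha^*)^{1,0}.\]
This form is $D''$-harmonic and $D''$-cohomologous to $\sum\dot p_je_{j-1}$ (see \cite{Hit87}). So
\[\|\alpha\|=\sqrt2\,\|\alpha''\|\le\sqrt2\,\Big\|\sum\dot p_je_{j-1}\Big\|\le t^C\|\dot p\| .\]
The variation of $\tr\phi^{j+1}$ is $\frac{j+1}2\tr(\phi^j(\alpha+\alpha^*)^{1,0})$. The $p_j$ are universal polynomials in $\tr\phi^2,\dots,\tr\phi^n$, and (2) follows.
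\end{proof}

\section{Spectral projections and flat frames}\label{sec:frames}

Write $L=L_q$ for the limiting spectral curve. Let $Z\subset\Sigma$ be the finite set over which the number of distinct eigenvalues of $\phi(q)$ is not maximal.

\subsection{Spectral projections}
Let $U$ be a coordinate disc and $L'$ a connected component of $L|_U$. Over compact subsets of $U$, let $\pi$ be the spectral projection of $\phi$ for those eigenvalues which, divided by $t$, are close to $L'$. Estimates of the following kind are due to Simpson, Mochizuki and Sagman--Smillie \cite{Sim90,Moc,SS}. We include the proof because our spectral curves vary.

\begin{Lemma}\label{decouple}
The following hold on compact subsets of $U$.
\begin{enumerate}
\item $\pi$ is bounded, and $\nabla\pi$ and $[\psi,\pi]$ are negligible.
\item If $s$ is tame and $\square s=0$ on $U$, then $[\pi,s]$ is negligible and $[\pi,Ds]$ is negligible in $L^2$.
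\item If $L'$ is the graph of a $1$-form $\lambda$, then $|(\phi-t\lambda)\pi|=o(t)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use the following consequence of the maximum principle. If $w\ge0$ is tame and $\Delta w\ge ct^2w-(\text{negligible})$ on a disc, then $w$ is negligible on smaller discs. To see this, compare $w$ with a multiple of $\cosh(c'tx)+\cosh(c'ty)$ plus a negligible constant.

Write $\phi=\Phi\,dz$. By the resolvent formula and the Cayley--Hamilton theorem, $\pi$ is a polynomial in $\Phi/t$ with bounded coefficients. So $\pi$ is bounded, and
\begin{equation}\label{comm}
t\,|[\pi,A]|\le C|[\Phi,A]|\quad\text{for all }A\in\End E .
\end{equation}

(1) In a unitary frame, $\pi=\left(\begin{smallmatrix}1&B\\0&0\end{smallmatrix}\right)$. Then $|\pi|^2=\rk\pi+|B|^2$ and $|[\pi,\pi^*]|\ge|B|$. By \eqref{comm}, $|[\Phi^*,\pi]|=|[\Phi,\pi^*]|\ge ct|B|$. Since $\square\pi=0$, \eqref{bochner} gives $\Delta|B|^2\ge ct^2|B|^2$. Hence $B$ is negligible, and so is $[\psi,\pi]=[\phi^*,\pi-\pi^*]$. Integrating \eqref{bochner} against a cutoff shows that the harmonic form $D\pi$ is negligible in $L^2$, and therefore pointwise.

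(2) Put $s'=[\pi,s]$. By (1) and the Leibniz rule, $\square s'$ is negligible. Since $[\pi,[\pi,s']]=s'$, \eqref{comm} gives $|[\psi,s']|\ge ct|s'|$. By \eqref{bochner}, $s'$ is negligible, and integration against a cutoff shows that $Ds'\approx[\pi,Ds]$ is negligible in $L^2$.

(3) Let $N=(\Phi-\tr(\Phi\pi)/\rk\pi)\,\pi$. It is holomorphic, commutes with $\Phi$, and has eigenvalues $o(t)$. Also $N/t$ is a polynomial in $\Phi/t$ with bounded coefficients. Hence
\[|[\Phi^*,N]|=|[\Phi,N^*]|\ge c|[N,N^*]|\ge c|N|^2-o(t^2).\]
The last inequality holds because a nonzero nilpotent matrix is not normal. For fixed $\epsilon>0$, \eqref{bochner} gives $\Delta|N|^2\ge c_\epsilon t^2|N|^2$ wherever $|N|^2\ge\epsilon t^2$. The same comparison shows that $|N|^2\le\epsilon t^2+(\text{negligible})$.
\end{proof}

\subsection{Cells}
On a simply connected subset of $\Sigma\setminus Z$, list the eigenforms of $\phi(q)$ with multiplicity as $\lambda_1,\dots,\lambda_n$. Choose harmonic functions $u_i$ with
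\[du_i=-2\re\lambda_i,\qquad u_i=u_j\ \text{ if }\lambda_i=\lambda_j .\]
Fix a coordinate $z$ centered at each $p\in Z$.

\begin{Definition}
A \emph{cell} is a set of one of two kinds:
\begin{itemize}
\item a closed parallelogram in a holomorphic chart of $\Sigma\setminus Z$, with affine coordinates $(x,y)\in[0,1]^2$;
\item a closed sector with \emph{vertex} $p\in Z$, containing no other point of $Z$, which in the chart $\log z$ is a half-infinite horizontal parallelogram with affine coordinates $(x,y)\in(-\infty,0]\times[0,1]$. On a sector we normalize $u_i(p)=0$.
\end{itemize}
Whenever $\lambda_i\ne\lambda_j$, we require that $\partial_y(u_i-u_j)$ vanish nowhere, and that $\partial_x(u_i-u_j)$ vanish nowhere on the sides $y=0$ and $y=1$.
\end{Definition}

Every point outside $Z$ is interior to a cell: take a small parallelogram with generic side directions. Every radial direction at $p\in Z$ is interior to a sector cell. Indeed, by Puiseux expansion, a nonzero difference $\lambda_i-\lambda_j$ equals $c_{ij}z^{r_{ij}}(1+o(1))\,d\log z$ with $c_{ij}\neq0$ and $r_{ij}>0$. On a short thin sector these coefficients have almost constant arguments, so generic choices of the $y$-direction and of the two bounding rays suffice.

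We can therefore fix finitely many cells $\sigma$ and compact sets $\sigma'$ that cover $\Sigma$, with each $\sigma'$ contained in the union of the interior and the vertex of $\sigma$. The same letters denote their lifts to $\widetilde\Sigma$.

Let $w=u_j-u_i$ on a cell. There is a corner $(x_0,y_0)$ such that $w$ is nondecreasing along every path
\[(x_0,y_0)\to(x,y_0)\to(x,y).\]
On a sector this corner may be the vertex. For a $1$-form $\beta$, let $H\beta$ be its integral along these paths, and put $H(b\,dx\wedge dy)=-(\int_{y_0}^yb\,dy)\,dx$. On a parallelogram, $dH+Hd$ is the identity on $1$-forms. By monotonicity, $H$ is bounded independently of $t$ for the norm $\sup e^{-tw}|\cdot|$. On a sector the bound still holds for $1$-forms, since the paths have bounded length in $\Sigma$. We apply $H$ to matrices entry by entry, with $w=u_j-u_i$ in the $(i,j)$ entry.

\subsection{Flat frames}
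The next proposition is a two-dimensional version of Levinson's method of asymptotic integration.

\begin{Proposition}\label{frames}
On each cell $\sigma$ there is a flat frame $X^\sigma=(X_1,\dots,X_n)$ with the following properties.
\begin{enumerate}
\item Uniformly in $P\in\sigma$ and $a\in\C^n$,
\begin{equation}\label{norm}
\Big|\sum a_iX_i\Big|(P)=e^{o(t)}\max_i|a_i|e^{tu_i(P)} .
\end{equation}
\item For each sheet $\lambda$, the coordinate projection onto the span of $\{X_i:\lambda_i=\lambda\}$ differs negligibly from the spectral projection $\pi_\lambda$ on compact subsets of the interior of $\sigma$.
\end{enumerate}
Moreover, every tame closed $\End E$-valued $1$-form has a tame primitive on $\sigma$.
\end{Proposition}

\begin{proof}
First let $\sigma$ be a parallelogram. The connection $D^0=\sum_\lambda\pi_\lambda\circ D\circ\pi_\lambda$ has curvature $\sum\pi_\lambda\,D\pi_\lambda\wedge D\pi_\lambda$. By Lemma \ref{decouple}, this curvature and $D-D^0$ are negligible. By the same lemma, a section $s$ of the image of $\pi_{\lambda_i}$ that is $D^0$-parallel along a path satisfies $d\log|s|=t\,du_i+o(t)$ on that path.

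At one corner choose orthonormal bases of the images of the $\pi_\lambda$, and scale the $i$th vector by $e^{tu_i}$. Transport them by $D^0$, first in $x$ and then in $y$. The resulting frame $X^0$ satisfies \eqref{norm}. In this frame the connection matrix of $D^0$ is block diagonal, and is the integral in $y$ of the curvature matrix. Hence the connection matrix $B$ of $D$ is negligible in the weighted norm $\max_{i,j}\sup e^{t(u_i-u_j)}|B_{ij}|$.

Solve $G=1-H(BG)$ by iteration. Since $dB=-B\wedge B$ and $dH=1-Hd$, the iteration converges together with its first derivatives, and $G-1$ is negligible in the weighted norm. The form $R=dG+BG$ satisfies
\[R=Hd(BG)=-H(B\wedge R),\]
so $R=0$. Thus $X=X^0G$ is flat and satisfies (1) and (2).

Now let $\sigma$ be a sector. Apply the above to the truncation $x\ge-k$, for each $k\in\N$. For almost all $m$, \eqref{norm} holds there within a factor $e^{t/k}$. Letting $k=k_m$ tend to infinity slowly enough gives a frame $X$ that satisfies \eqref{norm} outside a shrinking neighborhood of the vertex. By \eqref{simpson} it does so on all of $\sigma$.

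To prove (2), write $X=X'g$, where $X'$ is the frame of a fixed truncation. By \eqref{norm}, $|g_{ij}|e^{t(u_i-u_j)}$ is tame on that truncation. If $\lambda_i\ne\lambda_j$, then $u_i-u_j$ has no interior maximum, so this quantity is negligible on interior compact sets. The coordinate projections of $X$ and $X'$ therefore differ negligibly there.

For the last assertion, write the form in the frame $X$ and apply $H$.
\end{proof}

We choose the frames equivariantly, so that $X^{\gamma\sigma}=\rho(\gamma)X^\sigma$.

\section{Holonomy asymptotics}\label{sec:hol}

\subsection{Derivations}
The ultrapower $\K=\C^\N/\Uu$ is an algebraically closed field. Let $\Gg$ be the space of real sequences modulo those that tend to zero. It is a totally ordered $\Q$-vector space containing $\R$. For $a\in\K^\times$ put
\[v(a)=\big[t^{-1}\log|a|\big]\in\Gg,\qquad v(0)=-\infty .\]
Then $v(ab)=v(a)+v(b)$ and $v(a+b)\le\max(v(a),v(b))$. Tame means $v\le0$, and negligible means $v<0$. The $\rho(\gamma)$ and the $X^\sigma$ are matrices over $\K$.

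The derivations below imitate the operator $\sum a_rx^r\mapsto\sum\nu(r)a_rx^r$ on generalized power series. Our use of them is close in spirit to the semialgebraic Sard theorem of \cite{KOS}.

\begin{Lemma}\label{deriv}
Let $\F_0\subset\F$ be countable subfields of $\K$, and let $\nu:\Gg\to\Q$ be a $\Q$-linear map that vanishes on $v(\F_0^\times)$. There is a derivation $\delta:\F\to\K$, vanishing on $\F_0$, such that
\begin{equation}\label{good}
\frac{\delta a}{a}\approx\nu(v(a))\qquad\text{for all }a\in\F^\times .
\end{equation}
\end{Lemma}

\begin{proof}
We may assume that $\F$ is algebraically closed. Write $\nu_a=\nu(v(a))$, and call $a$ \emph{good} for a derivation if $a=0$ or $a$ satisfies \eqref{good}. Products and quotients of good elements are good. Moreover,
\begin{equation}\label{sum}
a,b\text{ good and }v(a+b)=\max(v(a),v(b))\quad\Longrightarrow\quad a+b\text{ good}.
\end{equation}
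By Zorn's lemma there is a maximal pair $(\F',\delta)$, with $\F'\subset\F$, that extends $(\F_0,0)$ and has all its elements good.

Suppose that $\F'$ is not algebraically closed. Take $y$ algebraic over $\F'$ of least degree $d>1$, with minimal polynomial $f$, and extend $\delta$ to $\F'(y)$ in the unique way. Polynomials of degree less than $d$ split over $\F'$. So every element of $\F'(y)$ is a product of an element of $\F'$ and factors $y-a$ with $a\in\F'$. These factors again have degree $d$, so it suffices to prove that $y$ is good.

Among $0$ and the roots of $f'$, choose $a$ minimizing $v(y-a)$. Put $x=y-a$ and $f(a+T)=\sum c_iT^i$. Each root $b$ of $f'(a+T)$ has $v(x-b)\ge v(x)$, hence $v(x-b)=\max(v(x),v(b))$. Expanding $f'(y)=d\prod(x-b)$, and using $c_0=-\sum_{i\ge1}c_ix^i$, gives
\[v(xf'(y))=M:=\max_iv(c_ix^i).\]
Modulo elements with $v<M$ we have $(\delta c_i)x^i\equiv(\nu(M)-i\nu_x)c_ix^i$. Applying $\delta$ to $\sum c_ix^i=0$ therefore gives $(\delta x/x-\nu_x)\,xf'(y)\equiv0$. So $x$ is good. Since $v(x)\le v(y)$, \eqref{sum} shows that $y=x+a$ is good. This contradicts maximality.

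Thus $\F'$ is algebraically closed. Suppose that $y\in\F\setminus\F'$. We may prescribe $\delta y\in\K$ freely, and it suffices to make all the $y-a$, $a\in\F'$, good. This means that $\delta y$ lies in each of the balls
\[B_a=\{b\in\K:\ v(b-\delta a-\nu_{y-a}(y-a))<v(y-a)\}.\]
By \eqref{sum}, $B_{a'}\subset B_a$ whenever $v(y-a')\le v(y-a)$. If there is a smallest ball, choose $\delta y$ in it. Otherwise take a cofinal sequence $B_{a_k}$ with strictly decreasing radii, and points $b_k\in B_{a_k}$. For $j\ge k$ we have $|b_j-b_k|\le|y-a_k|$ for almost all $m$. A diagonal choice gives $b\in\K$ with $v(b-b_k)\le v(y-a_k)$ for every $k$, and this $b$ lies in every ball. Maximality is again contradicted, so $\F'=\F$.
\end{proof}

\subsection{Differentiating the flat connection}
Let $\delta$ be as in Lemma \ref{deriv}, with $\F$ containing the entries of all $\rho(\gamma)$ and $X^\sigma$. Then
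\[\zz_\delta(\gamma)=\delta(\rho(\gamma))\,\rho(\gamma)^{-1}\]
is a traceless cocycle over $\K$. Since $\Gamma$ is finitely presented, it is given by a sequence of cocycles for the $\rho_m$. We construct a representative of it.

The sheets over the interiors of the cells cover $L|_{\Sigma\setminus Z}$. Where the sheet $i$ over $\sigma$ coincides with the sheet $j$ over $\tau$, the difference $u^\tau_j-u^\sigma_i$ is locally constant, and near $Z$ it is zero. A partition of unity on $L|_{\Sigma\setminus Z}$ therefore gives smooth real functions $\theta_i^\sigma$ on the sheets, vanishing near the vertices, such that
\begin{equation}\label{theta}
\theta^\tau_j-\theta^\sigma_i=\nu(u^\tau_j-u^\sigma_i)\quad\text{where the sheets coincide.}
\end{equation}
Extend them by zero around the vertices. The forms $d\theta_i^\sigma$ patch to a closed $1$-form $\omega$ on $L$. It is independent of $m$ and vanishes over a neighborhood of $Z$. Summing the jumps \eqref{theta} along a loop $\beta$ in $L$ gives
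\begin{equation}\label{periods}
\int_\beta\omega=\nu\Big(-2\re\int_\beta\lambda\Big).
\end{equation}
The loop may pass over $Z$, since all the $u_i$ and $\theta_i$ vanish there. Define
\[\widehat\omega=\sum_{\text{sheets }\lambda}\omega|_\lambda\,\pi_\lambda,\qquad
\Theta^\sigma=(\delta X^\sigma)(X^\sigma)^{-1}-X^\sigma\theta^\sigma(X^\sigma)^{-1},\]
where $\theta^\sigma=\operatorname{diag}(\theta^\sigma_i)$. Let $\sigma''$ be the $1/t$-neighborhood of $\sigma'$. Choose a $\Gamma$-invariant partition of unity $\eta_\sigma$ subordinate to the $\sigma''$, with $|d\eta_\sigma|\le Ct$, and put $\Theta=\sum\eta_\sigma\Theta^\sigma$.

\begin{Proposition}\label{Theta}
\leavevmode
\begin{enumerate}
\item If $W\in\mathfrak{gl}(n,\F)$ is tame on $\sigma\cap\tau$, then $\delta W-\Theta^\sigma W+W\Theta^\tau$ is negligible on $\sigma''\cap\tau''$. In particular $\Theta\approx\Theta^\sigma$ on $\sigma''$.
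\item We have $\Theta(\gamma P)=\gamma\cdot\Theta(P)+\zz_\delta(\gamma)$ and $d\Theta\approx-\widehat\omega$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Write $W=X^\sigma A(X^\tau)^{-1}$. In the same frames, $\delta W-\Theta^\sigma W+W\Theta^\tau$ has entries
\begin{equation}\label{entry}
\delta A_{ij}-(\theta^\tau_j-\theta^\sigma_i)A_{ij}.
\end{equation}
Put $w=u^\tau_j-u^\sigma_i$. By \eqref{norm}, the hypothesis says that $v(A_{ij})\le w$ on $\sigma\cap\tau$. Any sequence $P_m\in\sigma''\cap\tau''$ converges to a point $P\in\sigma'\cap\tau'$. By \eqref{simpson} and \eqref{norm}, it suffices to show that the value of \eqref{entry} at $P_m$ has $v<w(P)$.

If $v(A_{ij})<w(P)$ this is clear, since $v(\delta a)\le v(a)$. Suppose that $v(A_{ij})=w(P)$. If $P\in Z$, then $w(P)=0$ and both $\theta$'s vanish near $P$. Otherwise $P$ is an interior minimum of the harmonic function $w$, so $w$ is locally constant and the two sheets coincide. In both cases $\theta^\tau_j-\theta^\sigma_i=\nu(v(A_{ij}))$ near $P$, and \eqref{good} gives the claim. Taking $W=1$ gives $\Theta^\sigma\approx\Theta^\tau$.

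(2) The first formula follows from $X^{\gamma\sigma}=\rho(\gamma)X^\sigma$. By (1), $d\Theta\approx\sum\eta_\sigma d\Theta^\sigma$. By Proposition \ref{frames}(2), $d\Theta^\sigma=-X^\sigma d\theta^\sigma(X^\sigma)^{-1}\approx-\widehat\omega$ on $\sigma''$.
\end{proof}

\subsection{The main theorem}
Fix $\gamma\in\Gamma$ and $1\le k<n$. Let $\chi(\rho)$ be the trace of the holonomy around $\gamma$ on $\Lambda^kE$. By Labourie \cite{Lab}, the holonomy of a Hitchin representation has real eigenvalues. They have a common sign, by deformation to a Fuchsian representation. Hence
\begin{equation}\label{trace}
e^{\ell_1+\dots+\ell_k}\le|\chi|\le\tbinom nk\,e^{\ell_1+\dots+\ell_k}.
\end{equation}

\begin{Theorem}[Gradient Estimate]\label{gradient}
Let $\gamma$ be primitive, and consider an admissible sequence with $\Sigma_m=\Sigma$. Then, uniformly over all complex cocycles $\zz$,
\[|d\chi(\zz)|\le e^{o(t)}\,|\chi|\,\|\zz\|_\Sigma .\]
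\end{Theorem}

The proof occupies Section \ref{sec:grad}. We first deduce the main theorem from it.

\begin{Theorem}\label{main}
For every $q\in\Bb$ and $\gamma\in\Gamma$, the limit $\ell^\infty(q,\gamma)=\lim_{t\to\infty}t^{-1}\ell(\rho_{t\cdot q},\gamma)$ exists, and its entries lie in $\Pp(q)$. The convergence is locally uniform in $q$.
\end{Theorem}

\begin{proof}
We may assume that $\gamma$ is primitive. Let $J$ be the set of all limits of $t^{-1}(\ell_1+\dots+\ell_k)(\rho_{t\cdot q'},\gamma)$ along sequences with $t\to\infty$ and $q'\to q$. On the connected set $\{t>1/\epsilon,\ |q'-q|<\epsilon\}$ this function is continuous, and it is bounded by \eqref{simpson}. So $J$ is a decreasing intersection of compact intervals, and is itself a nonempty interval.

We claim that $J\subset\Pp(q)$. Suppose that $r\in J\setminus\Pp(q)$, and take an admissible sequence realizing $r$. Then $v(\chi)=r$ by \eqref{trace}. Choose $\nu$ with $\nu(\Pp(q))=0$ and $\nu(r)=1$, and apply Lemma \ref{deriv} with $\F_0=\Q$. Since $\chi$ is an integer polynomial in matrix entries,
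\begin{equation}\label{unit}
\frac{d\chi(\zz_\delta)}{\chi}=\frac{\delta\chi}{\chi}\approx1 .
\end{equation}

By \eqref{periods}, $\omega=dg$ for a continuous function $g$ on $L$, which is locally constant over a neighborhood of $Z$. Put $\widehat g=\sum g|_{L'}\,\pi_{L'}$, where $L'$ runs over the components of $L$ above a small disc. These local expressions define a global section of $\End E$, and $D\widehat g\approx\widehat\omega$ by Lemma \ref{decouple}(1). By Proposition \ref{Theta}, the traceless part of $d(\Theta+\widehat g)$ is a negligible representative of $\zz_\delta$. Theorem \ref{gradient} now shows that $d\chi(\zz_\delta)/\chi$ is negligible, contradicting \eqref{unit}.

Since $\Pp(q)$ is countable, the interval $J$ is a single point of $\Pp(q)$. This holds for each $k$ and $q$. Convergence along all sequences $(t,q')\to(\infty,q)$, for every $q$, implies locally uniform convergence.
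\end{proof}

\section{The gradient estimate}\label{sec:grad}

\subsection{Changing the complex structure}

\begin{Proposition}\label{rational}
Consider an admissible sequence and real cocycles $\zz$ with nonzero cohomology classes. Let $\F_0\subset\K$ be the countable field generated by the entries of $\rho$ and $\zz$. Then $v(\|\zz\|_{\Sigma_m})$ lies in the $\Q$-span of $v(\F_0^\times)$.
\end{Proposition}

\begin{proof}
Put $a=\|\zz\|_{\Sigma_m}\in\K$, and suppose that the conclusion fails. Choose $\nu$ vanishing on $v(\F_0^\times)$ with $\nu(v(a))=1$.

Let $\alpha=dA$ be the harmonic representative of $\zz/a$, where $A(\gamma P)=\gamma\cdot A(P)+\zz(\gamma)/a$. Then $\|\alpha\|=1$, so $\alpha$ is tame. By Proposition \ref{frames} there are constant traceless matrices $Y_\sigma$ such that $s_\sigma=A-Y_\sigma$ is tame on $\sigma$. By \eqref{simpson} it is also tame on $\sigma''$. We choose the $Y_\sigma$ so that
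\[Y_{\gamma\sigma}=\gamma\cdot Y_\sigma+\zz(\gamma)/a .\]
Apply Lemma \ref{deriv} to a field containing $\F_0$, $a$, and the entries of the $X^\sigma$ and $Y_\sigma$. Put $\kappa=\delta a/a$, so that $\kappa\approx1$.

\emph{Step 1: $[\psi,\Theta]$ is negligible in $L^2$.} Since $\delta\rho=0$, the function $\Theta$ of Proposition \ref{Theta} is a section of $\End E$, and $D\Theta\approx-\widehat\omega$ is bounded. By Lemma \ref{poly}(1) and \eqref{sup}, the traceless part of $\Theta$ is tame. Only commutators with $\Theta$ occur below, so its trace plays no role. By \eqref{kahler},
\[\|[\psi,\Theta]\|^2\approx-\re(\widehat\omega,[\psi,\Theta]).\]
Moving the self-adjoint operator $\operatorname{ad}\psi$ onto $\widehat\omega$ and using Lemma \ref{decouple}(1), we see that the right side is negligible.

\emph{Step 2: $[\Theta,\alpha]$ is close to a representative of $-\kappa\zz/a$.} Put
\[G^\sigma=\delta Y_\sigma+[\Theta,s_\sigma],\qquad G=\sum\eta_\sigma G^\sigma .\]
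As $\delta$ kills $\rho$ and $\zz$, we have $G(\gamma P)=\gamma\cdot G(P)-\kappa\zz(\gamma)/a$. The matrix $W=Y_\sigma-Y_\tau=s_\tau-s_\sigma$ is tame on $\sigma\cap\tau$. By Proposition \ref{Theta}(1),
\[G^\sigma-G^\tau=\delta W-[\Theta,W]\approx0\quad\text{on }\sigma''\cap\tau''.\]
Next, $\square s_\sigma=0$, and $\widehat\omega$ vanishes near $Z$. So Lemma \ref{decouple}(2) gives $[d\Theta,s_\sigma]\approx0$ on $\sigma''$. Together these show that
\begin{equation}\label{dG}
dG\approx[\Theta,\alpha].
\end{equation}
The same lemma shows that the commutators of the components of $\widehat\omega$ with those of $\alpha=Ds_\sigma$ are negligible in $L^2$.

\emph{Step 3: $\kappa\alpha+[\Theta,\alpha]$ is negligible in $L^2$.} The function $\zeta=G+\kappa A$ is a traceless section of $\End E$, and $D\zeta=dG+\kappa\alpha$. Let $\varepsilon$ denote negligible numbers. Since $\alpha$ is orthogonal to exact forms, \eqref{dG} gives
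\[\|D\zeta\|^2=(dG,D\zeta)\le|([\Theta,\alpha],D\zeta)|+\varepsilon\|D\zeta\| ,\]
and
\[([\Theta,\alpha],D\zeta)=(\alpha,[\Theta^*,D\zeta])=-(\alpha,[D\Theta^*,\zeta]).\]
By Step 1, $(D\Theta^*)^*=D\Theta-2[\psi,\Theta]$ differs from $-\widehat\omega$ by a form that is negligible in $L^2$. The commutators of its components with those of $\alpha$ are therefore negligible in $L^2$. Hence $|([\Theta,\alpha],D\zeta)|\le\varepsilon\|\zeta\|$. By Lemma \ref{poly}(1), $\|D\zeta\|^2\le\varepsilon\|D\zeta\|$, which proves the step.

\emph{Step 4: the contradiction.} By Step 1, $[\phi,\Theta]$ and $[\phi^*,\Theta]$ are negligible in $L^2$. By Step 3, up to terms negligible in $L^2$,
\[\kappa\tr(\phi^j\alpha^{1,0})=-\tr(\phi^j[\Theta,\alpha^{1,0}])=-\tr([\phi^j,\Theta]\,\alpha^{1,0})=0 .\]
Likewise $\tr((\phi^*)^j\alpha^{0,1})$ is negligible in $L^2$, and its conjugate is $\tr(\phi^j(\alpha^*)^{1,0})$. By Lemma \ref{poly}(2), $\|\alpha\|$ is negligible. But $\|\alpha\|=1$.
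\end{proof}

\begin{Corollary}\label{change}
Consider an admissible sequence with $\Sigma_m=\Sigma$, and let $\Sigma'$ be another complex structure on $S$. Then $\|\zz\|_{\Sigma'}\le e^{o(t)}\|\zz\|_\Sigma$, uniformly over all real cocycles $\zz$ of $\rho_m$. Each norm is taken with the harmonic metric of $\rho_m$ on the surface indicated.
\end{Corollary}

\begin{proof}
Join $\Sigma$ to $\Sigma'$ by a smooth path $\Sigma^s$, $0\le s\le1$. By \eqref{simpson}, the harmonic map for $\Sigma$ has energy $O(t^2)$ on every $\Sigma^s$. So does the harmonic map for $\Sigma^s$, since it minimizes energy. The coordinates $p_j$ of $\rho_m$ in the Hitchin base of $\Sigma^s$ satisfy $|p_j|^{2/j}\le C|\phi|^2$ pointwise. As they are holomorphic, $p_j=O(t^j)$. Thus any sequence $s_m\in[0,1]$ gives an admissible sequence on $\Sigma^{s_m}$ with the same $\rho_m$ and $t_m$.

Suppose that the corollary fails. Then there are cocycles with $\|\zz\|_\Sigma=1$ and $\|\zz\|_{\Sigma'}\ge e^{ct}$. Form the field $\F_0$ of Proposition \ref{rational}, which does not involve the complex structure. Choose $r\in(0,c)$ outside the countable $\Q$-span of $v(\F_0^\times)$. For each $m$ the norm $\|\zz\|_{\Sigma^s}$ is continuous in $s$, so it equals $e^{rt}$ at some $s_m$. This contradicts Proposition \ref{rational}.
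\end{proof}

\subsection{Inserting a cylinder}

\begin{proof}[Proof of Theorem \ref{gradient}]
It suffices to treat real cocycles. By Scott's theorem \cite{Scott}, $\gamma$ lifts to a simple closed curve in a finite cover of $S$. Pullback preserves the Hitchin section and $\chi$, and multiplies $\|\zz\|$ by the square root of the degree. So we may assume that $\gamma$ is simple.

Normalize the symmetric space so that the distance from a point $o$ to $go$ is the Euclidean norm of the vector of logarithmic singular values of $g$ at $o$. Let $f$ be the harmonic map on $\widetilde\Sigma$, and write $\ell=\ell(\rho,\gamma)$. Then $f$ is $Ct$-Lipschitz and $|\ell|\le Ct$. Fix a base point $P_0$. In a suitable orthonormal basis at $f(P_0)$, the matrix $\rho(\gamma)$ is triangular with entries at most $e^{Ct}$. Conjugation by a diagonal matrix of powers of $e^{C't}$ makes its off-diagonal entries negligible compared with all its diagonal entries. So there is a point $o$, within distance $Ct$ of $f(P_0)$, that $\rho(\gamma)$ moves by at most $|\ell|+1$.

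For $M>0$, let $\Sigma(M)$ be obtained by cutting $\Sigma$ along the hyperbolic geodesic in the class of $\gamma$ and inserting the flat cylinder $\R/\mathbb Z\times[-1,M+1]$. Define an equivariant map as follows. Outside the cylinder use $f$. On each circle of $\R/\mathbb Z\times[0,M]$ use the broken geodesic through the points $\rho(\gamma)^jo$. On the two remaining collars interpolate along geodesics. By nonpositive curvature, the energy of this map is at most
\[M(|\ell|+1)^2+Ct^2,\]
with $C$ independent of $M$.

The harmonic map of $\Sigma(M)$ has no greater energy. So there is a circle $c=\R/\mathbb Z\times\{y_m\}$ whose image has squared length at most $(|\ell|+1)^2+Ct^2/M$. For $P\in c$, let $g_P$ be the holonomy around $c$ based at $P$. Let $d_P$ be its ordered vector of logarithmic singular values for the harmonic metric of $\Sigma(M)$. Then $|d_P|^2\le|\ell|^2+Ct^2/M$ for large $t$. Weyl's inequalities say that $d_P$ majorizes $\ell$, so $\langle d_P-\ell,\ell\rangle\ge0$. Therefore
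\[|d_P-\ell|^2\le|d_P|^2-|\ell|^2\le Ct^2/M .\]
By \eqref{trace}, $|\Lambda^kg_P|\le Ce^{Ct/\sqrt M}|\chi|$ for all $P\in c$.

Let $\alpha$ be the harmonic representative of $\zz$ on $\Sigma(M)$, acting on $\Lambda^kE$ as a derivation. The variation formula for holonomy is $d\chi(\zz)=\pm\oint_c\tr(\Lambda^kg_P\circ\alpha)$, and $\sup|\alpha|\le C_Mt\|\zz\|_{\Sigma(M)}$. With Corollary \ref{change} we get, for each fixed $M$,
\[|d\chi(\zz)|\le e^{Ct/\sqrt M+o(t)}\,|\chi|\,\|\zz\|_\Sigma .\]
Since $M$ is arbitrary, the theorem follows.
\end{proof}

\section{The $n$-cyclic and $(n-1)$-cyclic cases}\label{sec:cyclic}

In this section the only nonzero entry of $q$ is $q_b$, with $b=n$ or $n-1$, and $\mu$ is as in the introduction. The set $Z$ is the zero set of $q_b$, and the $n$ sheets are distinct away from it. The flat metric $|q_b|^{2/b}$ on $\widetilde\Sigma$ is CAT(0), with cone angles greater than $2\pi$. Its geodesics consist of straight segments that meet at zeros with angle at least $\pi$ on both sides. At each zero we take the coordinate $z$ with $q_b=z^d\,dz^b$, so that radial lines are straight.

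\begin{Theorem}\label{cyclic}
For all $P,P'\in\widetilde\Sigma$ and all $\gamma\ne1$,
\[\lim_{t\to\infty}\frac1t\log\big(\text{singular values of }T_{P,P'}(t)\big)=\mu([P,P']),\qquad \ell^\infty(q,\gamma)=\mu(c_\gamma).\]
\end{Theorem}

Singular values are taken with respect to the harmonic metrics at $P$ and $P'$. Fix $1\le k<n$ and any sequence $t_m\to\infty$. Let $\mu^k$ be the sum of the first $k$ entries of $\mu$, and put $d_k(P,P')=v(|\Lambda^kT_{P,P'}|)$. By \eqref{simpson}, $d_k$ is real and continuous. For the first formula we must show that $d_k(P,P')=\mu^k([P,P'])$.

\subsection{Steep sections}
For a flat section $Y$ of $\Lambda^kE$, normalized to have unit norm at some point, put $N_Y(P)=v(|Y|(P))$. On a cell write $Y=\sum Y_IX_I$ in the wedge basis, and put $u_I=\sum_{i\in I}u_i$. By \eqref{norm},
\begin{equation}\label{tropical}
N_Y=\max_{|I|=k}\big(v(Y_I)+u_I\big).
\end{equation}
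So $N_Y$ is convex along any straight segment with no zero in its interior, and its slope is at most the value of $\mu^k$ per unit length. Consequently
\begin{equation}\label{upper}
d_k(P,P')\le\mu^k([P,P']).
\end{equation}

Call $Y$ \emph{steep} along an oriented segment if $N_Y$ has this greatest slope there. Equality holds in \eqref{upper} exactly when some $Y$ is steep along all of $[P,P']$. By convexity, a section that is steep at the start of a straight segment stays steep up to the next zero. By \eqref{tropical}, such a section always exists.

A direction $e^{i\theta}$ is \emph{regular} if the numbers $\re(c_je^{i\theta})$ are distinct. All but finitely many directions at a point are regular. Let $\vartheta$ be a regular direction at a zero $p$, interior to a sector cell. Let $I^+$ and $I^-$ be the $k$-element sets for which $u_I$ has the greatest and the least slope in the direction $\vartheta$. Suppose that $N_Y(p)=0$. Then \eqref{tropical} shows:
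\begin{itemize}
\item $Y$ is steep on leaving $p$ in the direction $\vartheta$ if and only if $v(Y_{I^+})=0$;
\item $Y$ is steep on arriving at $p$ from the direction $\vartheta$ if and only if $v(Y_I)<0$ for all $I\ne I^-$.
\end{itemize}

Let $Y_\vartheta$ and $Y'_\vartheta$ be flat sections of $\Lambda^kE$ and $\Lambda^{n-k}E$, of unit norm at $p$, that are steep on arriving from $\vartheta$. They are unique up to factors $e^{o(t)}$ in modulus and errors negligible at $p$. The leading index of $Y'_\vartheta$ is the complement of $I^+$. So $Y$ is steep on leaving in the direction $\vartheta$ if and only if $v(Y\wedge Y'_\vartheta)=0$.

We call a pair $(\vartheta,\vartheta')$ of regular directions \emph{transverse} if $v(Y_\vartheta\wedge Y'_{\vartheta'})=0$. This means that sections that arrive steeply from $\vartheta$ leave steeply in the direction $\vartheta'$. The condition is locally constant in the pair.

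\subsection{Passing through a zero}
We use two properties of the limit maps $\xi^k:\partial\Gamma\to\mathrm{Gr}_k(\R^n)$ of a Hitchin representation.

The first is the Anosov property \cite{Lab}. Let $Y$ span $\Lambda^k\xi^k(a)$, and let $\widetilde Y$ be a flat section not proportional to $Y$. Then $|Y|/|\widetilde Y|\to0$ along any quasi-geodesic ray ending at $a$.

The second is the positivity of cross ratios, due to Martone and Zhang \cite[Section 3]{MZ}. If $a_1,a_2,a_3,a_4$ are in cyclic order, and $Y_i$ and $Y_i'$ span $\Lambda^k\xi^k(a_i)$ and $\Lambda^{n-k}\xi^{n-k}(a_i)$, then
\begin{equation}\label{cross}
|Y_1\wedge Y'_3|\,|Y_2\wedge Y'_4|\ge|Y_1\wedge Y'_4|\,|Y_2\wedge Y'_3| .
\end{equation}
Through the positivity of the limit curve \cite{FG}, this is Fischer's inequality for the principal minors of a totally positive matrix.

\begin{Lemma}\label{flag}
Suppose that the ray from a zero $p$ in a regular direction $\vartheta$ meets no other zero, and ends at $a\in\partial\Gamma$. Then $Y_\vartheta$ and $Y'_\vartheta$ may be taken to span $\Lambda^k\xi^k(a)$ and $\Lambda^{n-k}\xi^{n-k}(a)$.
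\end{Lemma}

\begin{proof}
Take a segment $[P_0,P_1]$ of the ray near $p$, with $P_0\ne p$. The zeros are uniformly separated. Beyond $P_1$, push the ray slightly away from each zero that it passes closely. This gives a path from $P_0$, within bounded distance of the ray, which stays a definite distance from all zeros. Its direction stays in a compact interval of regular directions around $\vartheta$.

Lemma \ref{decouple} applies uniformly along this path. In a frame of unit eigenvectors of $\phi$, flat sections of $\Lambda^kE$ therefore solve a linear system with negligible off-diagonal terms. The real parts of the diagonal terms are $t\dot u_I+o(t)$, and the one for $I^-$ is smaller than the others by at least $ct$. Backward transport thus preserves and contracts a cone of negligible aperture around the $I^-$ axis. So there is a unique line of solutions that stays in this cone for all time, and every other solution grows exponentially faster. By the Anosov property, this line is $\Lambda^k\xi^k(a)$.

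A generator $Y$ of the line has $dN_Y=du_{I^-}$ on $[P_0,P_1]$. As $P_0$ is arbitrarily close to $p$, $Y$ is steep on arrival. The same argument applies with $n-k$ in place of $k$.
\end{proof}

\begin{Lemma}\label{turn}
Two regular directions at a zero $p$ that make an angle at least $\pi$ on both sides are transverse.
\end{Lemma}

\begin{proof}
Suppose first that one angle equals $\pi$. A short geodesic through $p$ with these two directions is a limit of parallel straight segments that miss $p$. Equality holds in \eqref{upper} for those segments, hence for the limit. So some section is steep along the geodesic, and the pair is transverse.

Otherwise the directions $\vartheta'+\pi,\ \vartheta,\ \vartheta+\pi,\ \vartheta'$ are distinct, regular and cyclically ordered around $p$. Perturb $\vartheta$ and $\vartheta'$ so that the four rays meet no other zero. Their endpoints are then distinct and cyclically ordered. Lemma \ref{flag} and \eqref{cross} give
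\[v(Y_{\vartheta'+\pi}\wedge Y'_{\vartheta+\pi})+v(Y_\vartheta\wedge Y'_{\vartheta'})\ \ge\ v(Y_{\vartheta'+\pi}\wedge Y'_{\vartheta'})+v(Y_\vartheta\wedge Y'_{\vartheta+\pi}).\]
The right side is zero by the first case. Both terms on the left are at most zero, so both vanish.
\end{proof}

\subsection{Proof of Theorem \ref{cyclic}}
By Lemma \ref{turn}, equality holds in \eqref{upper} for every geodesic whose segments all have regular directions.

Suppose that $c_\gamma$ has only regular directions. Let $g$ be its holonomy on $\Lambda^kE$, based at a point of $c_\gamma$, and put $F=\mu^k(c_\gamma)$. Then $v(|g^j|)=jF$ for all $j\ge0$. Let $r$ be the spectral radius of $g$, and $N=\binom nk$. The Cayley--Hamilton theorem gives
\[NF\le\max_{1\le i\le N}\big(i\,v(r)+(N-i)F\big),\]
so $v(r)\geq F$. The reverse inequality is clear. This proves the formula for $\gamma$.

For arbitrary $\gamma$, replace $q_b$ by $e^{i\epsilon}q_b$. The flat metric and $c_\gamma$ are unchanged, and for small $\epsilon\ne0$ all directions of $c_\gamma$ become regular. Both sides of the formula are continuous in $\epsilon$, the left side by Theorem \ref{main}. Hence $\ell^\infty(q,\gamma)=\mu(c_\gamma)$ for all $\gamma$.

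The norm of an operator is at least its spectral radius. So equality holds in \eqref{upper} on any whole number of periods of a lift of $c_\gamma$, and therefore on every subsegment of such a lift.

It remains to approximate an arbitrary geodesic $[P,P']$, since both sides of \eqref{upper} are continuous. If it contains no zero, perturb it to a regular direction. Suppose that it contains a zero. The directions at a zero whose rays hit another zero are dense, since a sector free of zeros would contain arbitrarily large discs free of zeros. As cone angles exceed $2\pi$, we can rotate the first and last segments slightly about their zeros, keeping the path geodesic, so that it extends to a geodesic between two zeros $p$ and $p'$.

Extend this further to a complete geodesic making angles greater than $\pi$ on both sides at $p$ and at $p'$. Every complete geodesic with nearby endpoints also passes through $p$ and $p'$. Endpoints of axes of elements of $\Gamma$ are dense among pairs of boundary points. So the perturbed segment lies in a lift of some $c_\gamma$, and equality holds for it. \qed

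\section{Harmonic maps and the length compactification}

Let $f_t:\widetilde\Sigma\to SL(n,\R)/SO(n)$ be the harmonic map of $\rho_{t\cdot q}$. The vector distance from $f_t(P)$ to $f_t(P')$ is the vector of logarithmic singular values of $T_{P,P'}(t)$. In the $n$-cyclic and $(n-1)$-cyclic cases, Theorem \ref{cyclic} therefore determines all vector distances for the limit of the $f_t$ in an asymptotic cone:
\[\vec d\,(f_\infty(P),f_\infty(P'))=\mu([P,P']).\]
These distances do not depend on the ultrafilter. For $b\ge3$ the first entry of $\mu$ is comparable to flat length, so $f_\infty$ is a bi-Lipschitz embedding of $(\widetilde\Sigma,|q_b|^{2/b})$.

We return to arbitrary $q$. The radial compactification $\overline\Bb$ is the closed ball obtained by adding to $\Bb$ one endpoint for each ray $t\cdot q$, $q\ne0$. Parreau's Weyl chamber length compactification \cite{Par} adds to $Hit_n(S)$ the limits of the projective classes $[\ell(\rho,\cdot)]$ along diverging sequences.

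\begin{Corollary}\label{compact}
The map $q\mapsto\rho_q$ extends to a continuous surjection from $\overline\Bb$ onto the Weyl chamber length compactification. It sends the endpoint of the ray through $q$ to $[\ell^\infty(q,\cdot)]$.
\end{Corollary}

\begin{proof}
We first check that $\ell^\infty(q,\cdot)$ is not identically zero when $q\ne0$. Bochi's inequality \cite{Bochi} bounds the joint spectral radius of a finite set of $n\times n$ matrices by $C\max r(g)^{1/j}$. Here $r$ is the spectral radius, $g$ runs over products of $j\le N$ of the matrices, and $C$ and $N$ depend only on $n$.

If $\ell^\infty(q,\cdot)=0$, the images of a finite symmetric generating set of $\Gamma$ have joint spectral radius $e^{o(t)}$. They then have operator norm $e^{o(t)}$ for some norm, which we may take to be Euclidean by John's theorem. So the generators move some point of the symmetric space by $o(t)$. Geodesic interpolation gives an equivariant map of energy $o(t^2)$. But the least energy is that of $f_t$, which is at least $ct^2$ because $\phi(q)$ has a nonzero eigenvalue. This is a contradiction.

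Continuity of the extension now follows from the locally uniform convergence in Theorem \ref{main}. The image is compact and contains $Hit_n(S)$, so the extension is onto.
\end{proof}

\end{document}
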